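# Complete wetting in the planar Potts model: the exponents 1/3 and 2/3 and the Ferrari–Spohn law

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $q>4$, two ordered phases of the planar Potts model just below $T_c$ are separated by a layer of the disordered phase. We determine the behaviour of this layer as $T\uparrow T_c$, for every $q>4$, with the thermodynamic limit taken first. The surface tension has a $(T_c-T)^{2/3}$ singularity whose amplitude is given by the first zero of the Airy function. The thickness is of order $(T_c-T)^{-1/3}$, and its statistics along the interface converge to those of the Ferrari–Spohn diffusion. The interfacial adsorption is asymptotic to an identified constant times $(T_c-T)^{-1/3}$, which proves a long-standing prediction of the physics literature.

## 1. Introduction

### 1.1 Setting

Fix $q>4$, and define $\lambda>0$ by $2\cosh\lambda=\sqrt q$. For integer $q$, consider the Potts model $(s_z)$ at inverse temperature $\beta\ge\beta_c=\log(1+\sqrt q)$ on the strip $\{-n,\dots,n\}\times\mathbb Z$. Put $N=2n+1$, and define $h\ge0$ by
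$$e^\beta-1=\sqrt q\,e^{h},\qquad\text{so that}\qquad h\sim(1+q^{-1/2})(\beta-\beta_c).$$
Let $\mu_n^{12}$ have boundary colour 1 at heights $\ge0$ and colour 2 below. Let $\mu_n^{11}$ have boundary colour 1 everywhere. The *surface tension* and the *interfacial adsorption* are
$$\tau(h)=-\lim_{n\to\infty}\frac1N\log\frac{Z_n^{12}}{Z_n^{11}},\qquad W_n(h)=\frac1N\sum_z\Big(\mu_n^{12}(s_z\notin\{1,2\})-\mu_n^{11}(s_z\notin\{1,2\})\Big).$$

We use the dual random-cluster representation, which makes sense for all real $q>4$. Let $\mathbb L=\mathbb Z^2+(\frac12,\frac12)$. Let $G_{n,m}$ be its subgraph in $[-n-\frac12,n+\frac12]\times[-m-\frac12,m+\frac12]$, and put $G_n=G_{n,\infty}$. Let $\phi_h^G$ be the free random-cluster measure on $G$, with weights
$$(\sqrt q\,e^{-h})^{|\omega|}\,q^{\#\text{clusters}}.$$
We write $\phi_h$ when $G=\mathbb L$. With $a=(-n-\frac12,-\frac12)$ and $b=(n+\frac12,-\frac12)$,
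$$Z_n^{12}/Z_n^{11}=\phi_h^{G_n}(a\leftrightarrow b).$$
This defines $\tau(h)$ for real $q$. It is also the inverse correlation length of $\phi_h$.

Under $\mathbb P_{n,h}=\phi_h^{G_n}(\,\cdot\mid a\leftrightarrow b)$, the dual $\omega^*$ is the Edwards–Sokal configuration of $\mu_n^{12}$. Let $K$ be the cluster of $a$. The **wetting layer** $D\subset\mathbb R^2$ is $K$ together with everything it surrounds. Given $D$, the Potts model has free boundary conditions inside $D$ and monochromatic ones on either side of it.

The **thickness** $w(x)$ is the number of sites of $\mathbb Z^2$ in $D$ with abscissa $x$. We also write $\bar w(x)\ge w(x)$ for the diameter of $D\cap(\{x\}\times\mathbb R)$, and $|\partial D|$ for the number of edges in the boundary of $D$.

### 1.2 Results

Let $\Delta$ be the jump of the edge density at the transition, and $\theta_c$ the jump of the percolation probability. Baxter's formulas, proved in [DA], are
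$$\Delta=\tanh\frac\lambda2\prod_{j\ge1}\tanh^2(j\lambda),\qquad\theta_c=\prod_{j\ge1,\ 4\nmid j}(1-e^{-2\lambda j}).$$
Let $\chi>0$ be the variance per unit length of a single order–disorder interface at $T_c$. It is defined in (A5) below. Define the scales
$$\ell=\Big(\frac{\chi}{2\Delta h}\Big)^{1/3},\qquad L=\frac{\ell^2}{\chi},\qquad\text{so that}\qquad2\Delta h\,\ell=\frac1L .$$
Let $-\alpha=-2.338\ldots$ be the first zero of the Airy function, and let $\psi(y)=\mathrm{Ai}(y-\alpha)/|\mathrm{Ai}'(-\alpha)|$. The *Ferrari–Spohn diffusion* $(\xi_t)$ [FS] is the stationary diffusion on $(0,\infty)$ with generator $\partial^2+2(\psi'/\psi)\partial$. Its invariant density $\psi^2$ has mean $2\alpha/3$.

**Theorem 1 (surface tension).** For every real $q>4$, as $h\downarrow0$,
$$\tau(h)=\tau(0)+(1+o(1))\,\frac{\alpha}{L}=\tau(0)+(1+o(1))\,\alpha\,(4\chi\Delta^2)^{1/3}\,h^{2/3}.$$

Equivalently, the correlation length of the high-temperature Potts model reaches its finite value at $T_c$ with a cusp of exponent $2/3$.

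**Theorem 2 (law of the thickness).** Let $q>4$ be real, let $0=t_1<\dots<t_d$, and let $f:\mathbb R^d\to\mathbb R$ be bounded and Lipschitz. Put
$$f_x=f\big(w(x+\lfloor t_1L\rfloor)/\ell,\dots,w(x+\lfloor t_dL\rfloor)/\ell\big).$$
For every $\varepsilon>0$ and all sufficiently small $h>0$,
$$\mathbb P_{n,h}\Big(\Big|\frac1N\sum_{x=-n}^nf_x-\mathbb Ef(\xi_{t_1},\dots,\xi_{t_d})\Big|>\varepsilon\Big)\longrightarrow0$$
exponentially fast as $n\to\infty$.

**Theorem 3 (adsorption).** For real $q>4$, the upper and lower limits in $n$ of $\frac1N\mathbb E_{n,h}\sum_xw(x)$ both equal $(1+o(1))\frac{2\alpha}3\ell$ as $h\downarrow0$. For integer $q\ge5$, the upper and lower limits in $n$ of $W_n(h)$ both equal
$$(1+o(1))\,\frac{q-2}q\,\theta_c\,\frac{2\alpha}3\Big(\frac\chi{2\Delta}\Big)^{1/3}h^{-1/3}.$$

### 1.3 Previous work

The study of Potts interfacial adsorption goes back to [SP]; see also [DS]. The law $W\propto(T_c-T)^{-1/3}$ at a first-order transition is predicted by interface-wandering arguments [SHK]. For the Potts model it is supported by a large-$q$ Hamiltonian computation and by numerics [CISS].

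*At $T_c$*, wetting was first studied for large $q$ through surface tensions [BL, MMRS]. Dober, Glazman and Ott proved, for all $q>4$, that an order–disorder interface converges to a Brownian bridge [I], and that the two boundaries of the layer converge to a Brownian watermelon [II].

*At fixed $T<T_c$*, the layer has thickness of order one [CIV] and $\tau$ is analytic [DAG]. Neither result is uniform as $T\uparrow T_c$. To my knowledge, neither exponent was known for any $q$.

The closest rigorous analogues concern one interface above a wall. They treat area-tilted random walks [ISV] and the Ising model in a small magnetic field [V, GG, IOSV]. The area-tilt picture and the role of the Airy operator are taken from these works and from the physics literature.

### 1.4 Method

The couplings in [I, II] require the self-dual point. Moreover, the configurations that matter at $h>0$ have probability $e^{-cN/L}$ at $h=0$, so an invariance principle cannot detect them. The proof has three new ingredients.

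1. An area law compares the weights of a given layer at $h>0$ and at $h=0$ (Section 3).
2. At $h=0$, the thickness agrees in most columns with the gap between two Ashkin–Teller crossings, up to an event exponentially unlikely *in $N$* (Section 6).
3. A cutting argument excludes very thick parts of the layer (Section 8).

The critical-point results that we use from the preprints [I, II] are stated in Section 2.

Constants $c,C>0$ may change from line to line. They do not depend on $n$, $h$ or the box size $k$, unless a subscript says so.

## 2. Known results used

### 2.1 Random-cluster facts

See [G] for background.

**(F1)** Cluster diameters have exponential tails under $\phi_0$ [DGHMT]. Every free measure on a subgraph, with edge weights at most $\sqrt q$, is dominated by $\phi_0$. Given one cluster, the rest of the configuration follows the free measure on the remaining graph. For $G'\subset G$, the two free measures can be coupled to agree off those clusters of the larger configuration that touch $G\setminus G'$.

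The edge density $\rho(h)$ of $\phi_h$ tends to $\rho:=\rho(0)$ as $h\downarrow0$. The critical wired density is $1-\rho$, so $\Delta=1-2\rho$.

**(F2)** By FKG and reflection symmetry, two points whose abscissae differ by $d$ are connected with $\phi_h$-probability at most $e^{-\tau(h)d}$. For $n\le m\le\infty$ we have $\phi_h^{G_{n,m}}(a\leftrightarrow b)=e^{-\tau(h)N+o(N)}$. For fixed $h>0$, Ornstein–Zernike theory [CIV], which applies by [DRT], gives
$$\phi_h^{G_n}(a\leftrightarrow b)\ge c_hN^{-1/2}e^{-\tau(h)N}.$$

**(F3)** The probability that prescribed subgraphs of $G'\subset G$ are clusters is at least as large under $\phi_h^{G'}$ as under $\phi_h^G$. Indeed, by FKG the edges leaving them are more likely to be closed.

### 2.2 The Ashkin–Teller representation at $h=0$

Let $G=G_{n,m}$ with $c_0n\le m<\infty$, where $c_0\ge1$ is a constant from [II]. The modified Ashkin–Teller random-cluster measure $\Phi_G$ [II, Def. 3.5] is a finite-energy measure on pairs of edge sets $\eta$ in $\mathbb Z^2$ and $\zeta$ in $\mathbb L$ that do not cross each other. In the notation of [II], $\eta=\omega_\tau$ and $\zeta=\omega_{\tau\tau'}^*$, and our $\omega$ is the dual of theirs.

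The infinite-volume measure $\Phi$ is symmetric under exchanging the two lattices, and its $\eta$- and $\zeta$-clusters have diameters with exponential tails. Put $a'=a-(1,0)$ and $b'=b+(1,0)$, and let
$$\mathcal X=\{\eta\text{ joins }(-n-1,0)\text{ to }(n+1,0),\ \text{ and }\zeta\text{ joins }a'\text{ to }b'\}.$$
Write $\mathbb L\setminus\eta$ for $\mathbb L$ without the edges that cross $\eta$, and define $\mathbb Z^2\setminus\zeta$ in the same way.

**(A1) Coupling** [II, Lemmas 3.3, 3.4, 3.6]. Sample $(\eta,\zeta)$ from $\Phi_G(\cdot\mid\mathcal X)$. Give each component of $\mathbb L\setminus\eta$ a spin $\sigma$, and each component of $\mathbb Z^2\setminus\zeta$ a spin $\sigma^*$. The spin is $+$ for components reaching the upper boundary, $-$ for those reaching the lower boundary, and an independent fair sign otherwise. Then, independently for each edge $e$ of $G$:

- $e$ is closed if $\sigma$ differs at its ends;
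- $e$ is open if $\sigma^*$ differs at the ends of $e^*$;
- otherwise $e$ is open with probability $e^{-\sigma\sigma^*\lambda/2}/(2\cosh\frac\lambda2)$.

The resulting $\omega$ has law $\phi_0^G(\cdot\mid a\leftrightarrow b)$.

Given $\omega$, the spins are constant on clusters of $\omega$ and of $\omega^*$. We have $\sigma=-$ on $K$, and $\sigma^*=+$ (resp. $-$) on the upper (resp. lower) boundary cluster of $\omega^*$. Every other cluster obtains its spin from the cluster surrounding it by an independent biased coin.

**(A2) Infinite volume** [GP; I, §§4–5]. Apply the same rule under $\Phi$, with prescribed signs on the two infinite components. If these signs agree, then $\omega\sim\phi_0$, and the spins given $\omega$ are produced by the same coins. If they disagree, then $\omega^*\sim\phi_0$. The second case follows from the first by exchanging the lattices and flipping $\sigma$.

**(A3) Monotonicity** [II, Lemma 3.8, Cor. 3.10]. The measure $\Phi_G$ satisfies FKG for the order in which $\eta$ increases and $\zeta$ decreases. Let $\gamma$ be a path from $a'$ to $b'$. Given $\gamma\subset\zeta$ and everything below $\gamma$, the part of $\eta$ above $\gamma$ is dominated by its unconditioned law.

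**(A4) Ratio mixing** [II, Lemma 5.4]. Let $F\subset F'$ be sets of edges in $[-n+1,n-1]\times[-m+1,m-1]$. If $E$ depends on $F$, and $E'$ on the complement of $F'$, then
$$\Big|\frac{\Phi_G(E\mid E')}{\Phi(E)}-1\Big|\le C\sum_{e\in F}e^{-c\,d(e,(F')^c)}$$
whenever the right side is less than $0.1$. Letting $G$ grow gives the same for $\Phi$ in place of $\Phi_G$.

**(A5) Renewal structure** [II, Thm 5.1]. There is $\nu>0$ with the following property. Let $\mathcal C$ be the $\eta$-cluster of $0$. For $x_1$ large and $|x_2|\le cx_1$, the measure $e^{\nu x_1}\Phi(\mathcal C\in\cdot\,,\,x\in\mathcal C)$ is within total variation $e^{-cx_1}$ of a constant multiple of the following measure. Concatenate an initial piece, any number of i.i.d. middle pieces and a final piece, all independent, and restrict to total displacement $x$.

All displacements have exponential tails. At every junction $v$, the concatenation lies in $v+\{|y_2|\le|y_1|\}$. The displacement $(X_1,X_2)$ of a middle piece has support $\{X_1\ge\max(1,|X_2|)\}$ and is symmetric in $X_2$. We set
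$$\chi=\mathbb EX_2^2/\mathbb EX_1 .$$

Two standard consequences will be used.

- We always have $\Phi(x\in\mathcal C)\le e^{-\nu x_1}$. By Cramér's bound and convexity of the decay rate, $\Phi(x\in\mathcal C)\le e^{-(\nu+c)x_1}$ outside the above range of slopes.
- Fix $\delta\in(0,1)$ and take $k$ large. By Chernoff's bound, the concatenations in which pieces longer than $k$ have total length above $\delta x_1$ have mass at most $Ce^{-c\delta x_1}$.

**(A6)** [II, Lemmas 5.15, 4.1, 4.2, with FKG]. We have $\Phi_G(\mathcal X)\le Ce^{-2\nu N}$. In (A1), the probability that some point of $\partial D$ is farther than $r$ from both clusters realising $\mathcal X$ is at most $Cm^4e^{-cr}$.

We generate the signs and coins in (A1) from i.i.d. labels on vertices and edges. A component uses the label of its lexicographically first vertex. Let $\mathbf P$ be the product of $\Phi_G$ with the law of the labels.

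**Lemma 2.1.** Uniformly in $n$, $m$ and events $E$ for $\omega$,
$$\phi_0^G(E,\ a\leftrightarrow b)\asymp\mathbf P(E,\ \mathcal X).$$

*Proof.* By (A1), it suffices to show $\phi_0^G(a\leftrightarrow b)\asymp\Phi_G(\mathcal X)$. The proofs of [II, Lemmas 3.3 and 3.6] are identities between weights, and we keep track of their constants. Put $\mathbf c=2\cosh\frac\lambda2$ and $\mathbf c_b=e^{\lambda/2}$, and let $t$ be the number of boundary tiles.

The weight of $\omega$ is proportional to $\sqrt q^{\,\#\text{loops}}$. Orienting the loops shows that the sum of this quantity over $\{a\leftrightarrow b\}$ is, up to a bounded factor, $e^{-\lambda t/4}$ times the six-vertex partition function with Dobrushin boundary spins. Expanding each tile shows that this partition function is, up to a bounded factor,
$$\sum_{(\eta,\zeta)\in\mathcal X}(\mathbf c-2)^{\#\{\text{tiles in neither }\eta\text{ nor }\zeta\}}\,(\mathbf c_b-1)^{\#\{\text{boundary tiles not in }\eta\}}\,2^{\#\{\text{inner components of }\mathbb L\setminus\eta\text{ and }\mathbb Z^2\setminus\zeta\}}.$$
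With all boundary spins $+$, the same two computations give the same identities without the restrictions $a\leftrightarrow b$ and $\mathcal X$. By Euler's formula, the summand is proportional to $\Phi_G(\eta,\zeta)$ up to a factor 2. Dividing proves the lemma. ∎

Together with (A6) and (F2), this gives
$$\tau(0)\ge2\nu.\tag{2.1}$$

## 3. The area law

Write $\phi(D)$ for the probability that the layer equals $D$. This event says that $\partial D$ is open and that the edges leaving $D$ are closed. Given it, $\omega$ outside $D$ and $\omega^*$ inside $D$ follow independent free measures.

**Lemma 3.1.** There is $c_1>0$ with the following property. Let $S$ be a finite set of edges such that every subgraph of diameter $d$ contains at most $2c_1(d+1)/h$ of them. For every critical free measure $\phi$,
$$\phi\big[e^{h|\omega\cap S|}\big]\le e^{(\rho+o(1))h|S|}\qquad(h\downarrow0),$$
uniformly in $S$ and $\phi$.

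*Proof.* Take a square grid of mesh $j=\lfloor h^{-1/4}\rfloor$. Let $Z$ count the open edges of $S$ whose cluster touches the grid.

Go through the edges $e\in S$ in order. Reveal the cluster $\mathcal C_e$ of one endpoint of $e$, unless it is already revealed. By (F1), the conditional exponential moment of the resulting increment of $hZ$ is at most
$$1+h\,\phi_0\big[|\mathcal C_e|\,e^{2c_1(\operatorname{diam}\mathcal C_e+1)};\ \mathcal C_e\text{ touches the grid}\big]\le1+Che^{-c\,d(e,\text{grid})},$$
provided $c_1$ is small. Averaging over positions of the grid, we find one for which $\phi[e^{hZ}]\le e^{Ch|S|/j}$.

Given the clusters touching the grid, the remaining configurations in different cells are independent, and each is dominated by $\phi_0$. A cell containing $s$ edges of $S$ therefore contributes a factor at most $1+h\rho se^{2hj^2}$. Since $j\to\infty$ and $hj^2\to0$, the lemma follows. ∎

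**Proposition 3.2 (area law).** As $h\downarrow0$, uniformly in $G=G_{n,m}$ with $m\le\infty$ and in $D$,
$$-(2\Delta+o(1))h\sum_xw(x)-Ch|\partial D|\ \le\ \log\frac{\phi_h^G(D)}{\phi_0^G(D)}\ \le\ -(2\Delta-o(1))h\sum_x\Big(w(x)\wedge\frac{c_1}h\Big)+Ch|\partial D| .$$

*Proof.* We may assume $m<\infty$. Give each edge its own parameter $h_e\in[0,h]$. Then
$$\partial_{h_e}\log\phi(D)=\phi(e\text{ open})-\phi(e\text{ open}\mid D).\tag{3.1}$$
For $e\not\subset D$, this lies in $[0,Ce^{-c\,d(e,\partial D)}]$ by (F1). For $e\subset D$, it is at most $0$ by FKG.

*Lower bound.* Raise all the $h_e$ together. For $e\subset D$, apply (F1) to $\omega$ and to $\omega^*$. This shows that (3.1) is at least $\rho(h)-(1-\rho)-Ce^{-c\,d(e,\partial D)}$. There are at most $2\sum w(x)+|\partial D|$ such edges. Integrating gives the bound.

*Upper bound.* In each column $x$, select $w(x)\wedge\lfloor c_1/h\rfloor$ unit squares of $D$. Let $S$ consist of their top and left sides. First raise $h_e$ from $0$ to $h$ on $S$ only. This multiplies $\phi(D)$ by
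$$\frac{\phi_0^G[e^{-h|\omega\cap S|}\mid D]}{\phi_0^G[e^{-h|\omega\cap S|}]}\le\frac{e^{-(1-\rho-o(1))h|S|}}{e^{-\rho h|S|}}.$$
The numerator is bounded by Lemma 3.1, applied to $\omega^*$ inside $D$. The denominator is bounded by Jensen's inequality. Now raise the remaining $h_e$. By the bounds following (3.1), this multiplies $\phi(D)$ by at most $e^{Ch|\partial D|}$. ∎

## 4. Two random walks with an area tilt

Let $U,U'$ be independent walks with step $(X_1,X_2)$. We interpolate them linearly and view them as 1-Lipschitz functions of the abscissa. A *common renewal* is an abscissa at which both walks have a junction. Gaps between common renewals, and overshoots, have exponential tails [II, §5.4]. By Donsker's theorem, $(U,U')(tL)/\ell$ converges to a pair of independent standard Brownian motions.

Let $Y$ be Brownian motion with generator $\partial^2$, and define
$$Q_tu(y)=e^{\alpha t}\,\mathbb E_y\big[e^{-\int_0^tY}u(Y_t);\ Y>0\text{ on }[0,t]\big].$$
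This is the semigroup of the Dirichlet operator $\partial^2-y+\alpha$ on $L^2(0,\infty)$. That operator has discrete spectrum and a simple top eigenvalue $0$, with eigenfunction $\psi$. Hence $Q_t$ converges exponentially fast in norm to the projection on $\psi$. The kernels $Q_1(y,\cdot)$ are bounded in $L^2$ uniformly in $y$, and $Q_11(y)\le Ce^{-y}$.

**Lemma 4.1.** Let $f$ be as in Theorem 2, with $\mathbb Ef(\xi_{t_1},\dots,\xi_{t_d})=0$, and let $\varepsilon>0$. There are $\kappa\in(0,1]$ and $M<\infty$ with the following property. Put
$$F(y_1,\dots,y_d)=\kappa f(y_1,\dots,y_d)-(y_1^+\wedge M),\qquad Z_t=(U-U')(tL)/\ell .$$
For all large $\ell$, all $S>0$ and all starting points with abscissae $\le0$,
$$\mathbb E\Big[e^{\int_0^SF(Z_{t+t_1},\dots,Z_{t+t_d})\,dt};\ U-U'\ge-1\text{ at all common renewals in }[0,SL]\Big]\le Ce^{-(\alpha-\varepsilon\kappa)S},$$
where $C$ depends on $f$ and $\varepsilon$.

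*Proof.* Let $I=\int_0^{T-t_d}f(Y_{t+t_1},\dots,Y_{t+t_d})\,dt$. We claim that, uniformly in $y$ and in large $T$,
$$\mathbb E_y\big[e^{-\int_0^TY};Y>0\big]\le Ce^{-\alpha T},\qquad\mathbb E_y\big[I^2e^{-\int_0^TY};Y>0\big]\le CTe^{-\alpha T}.\tag{4.1}$$
The first bound follows from the properties of $Q_t$.

For the second, let $Q^f$ be the bounded operator obtained by inserting $f(Y_{t_1},\dots,Y_{t_d})$ into the definition of $Q_{t_d}$. By assumption, $\langle\psi,Q^f\psi\rangle=0$. A pair of times with $s\ge1$ and $s+t_d\le t\le T-1-t_d$ contributes $e^{-\alpha T}$ times
$$\big\langle Q_1(y,\cdot),\ Q_{s-1}\,Q^f\,Q_{t-s-t_d}\,Q^f\,Q_{T-t-t_d}1\big\rangle=O\big(e^{-cs}+e^{-c(t-s)}\big).$$
The other pairs $s\le t$ have measure $O(T)$, and each contributes $O(e^{-\alpha T})$. This proves (4.1).

Take $\kappa=A/T$, and use
$$e^{\kappa I}\le e^{\varepsilon A/2}+e^{A\|f\|_\infty}\big(2I/(\varepsilon T)\big)^2 .$$
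Choose $A$ large, then $T$, then $M$. We obtain $\kappa\le1$, $\kappa t_d\|f\|_\infty\le1$ and
$$\sup_{y\ge0}\mathbb E_y\big[e^{\kappa I-\int_0^TY\wedge M};\ Y\ge0\big]\le\tfrac1{10}\,e^{-(\alpha-\varepsilon\kappa)T}.\tag{4.2}$$
Here we used that, for fixed $T$, the error caused by truncating at $M$ tends to $0$ uniformly in $y$.

Now cut the walks into blocks, starting at the first common renewal after $0$. Each block ends at the first common renewal at distance at least $TL$ from its start. On the last $t_d$ time units of a block, bound $f$ by $\|f\|_\infty$. This costs a factor at most $e$, and makes the contribution of the block depend on that block only.

Consider $\exp\int(F+\alpha-\varepsilon\kappa)$ over one block, multiplied by the indicator of the constraint in that block. By Donsker's theorem and (4.2), its conditional expectation is at most $e/10+o(1)<\frac12$. This is uniform in the starting height, because $F$ is bounded and Lipschitz. The initial and final incomplete blocks contribute factors of bounded expectation. Summing the geometric series over the number of complete blocks proves the lemma. ∎

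## 5. The upper bound on the surface tension

**Proposition 5.1.** We have $\tau(h)\le2\nu+(\alpha+o(1))/L$ as $h\downarrow0$. Consequently $\tau(0)=2\nu$.

*Proof.* The second claim follows from the first, (2.1) and the monotonicity of $\tau$. By (F2), the first claim needs a lower bound on $\phi_h^G(a\leftrightarrow b)$ for only one suitable value of $n$.

*Step 1: a Brownian estimate.* Fix $\varepsilon>0$, and let $\mathcal Q=[1,2]\times[-2,-1]$. Let $B,B'$ be independent standard Brownian motions. Their sum and difference are independent, and the difference is distributed as $Y$. By the convergence of $Q_t$,
$$\inf_{z\in\mathcal Q}\mathbb E_z\big[e^{-\int_0^T(B-B')};\ B>B',\ (B_T,B_T')\in\operatorname{int}\mathcal Q\big]\ge cT^{-1/2}e^{-\alpha T}$$
for large $T$. Choose $T$, and then $M\ge10$, so that the infimum exceeds $e^{-(\alpha+\varepsilon)T}$ even with the additional constraints
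$$B-B'>1/M,\qquad|B|<M,\qquad|B'|<M\qquad\text{on }[0,T].\tag{5.1}$$

*Step 2: an event for the walks.* Choose $r=2^{-j}\ell\in[\log^2\ell,2\log^2\ell)$. Use the following consecutive stages:

- opening stages of scales $s=r,2r,\dots,\ell/2$, each of length $s^2$;
- $\lfloor\ell^{1/4}\rfloor$ main stages of scale $\ell$, each of length $TL$;
- closing stages of scales $s=\ell,\ell/2,\dots,2r$, each of length $s^2$.

Choose $n$ so that the stages fill $[-n+r,n-2r]$ up to rounding, and let $m=\lceil c_0n\rceil$. Then $N/L\asymp\ell^{1/4}$. Each stage is stopped at the first common renewal after its nominal end.

Start the pair in $r\mathcal Q$. In a stage of scale $s$, require that common renewals are at most $\sqrt s$ apart. Require also that the pair ends in $s'\mathcal Q$, where $s'$ is the next scale, with $s'=r$ after the last stage. In opening and closing stages, require $U,-U'\in[s/4,8s]$. In main stages, require (5.1) after rescaling. Call the resulting event $\mathcal E$.

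By Donsker's theorem, each opening or closing stage succeeds with probability at least $c$. These stages enclose total area $O(\ell^3)=O(1/h)$. Therefore
$$\mathbb E\big[e^{-2\Delta h\int(U-U')};\ \mathcal E\big]\ge\ell^{-C}e^{-(\alpha+\varepsilon)N/L}.\tag{5.2}$$

*Step 3: transfer to $\Phi_G$.* Attach fixed initial and final pieces, and apply (A5). This turns (5.2) into a bound for two independent clusters under $\Phi\otimes\Phi$, with an extra factor $n^{-C}e^{-2\nu N}$. The clusters lie within $C\sqrt\ell$ of the graphs of $U$ and $U'$. In particular, they determine $\int(U-U')$ up to $C\sqrt\ell N$.

The clusters are at distance at least $cr$ from each other and from the boundary of $G$. By (A4), we may replace $\Phi\otimes\Phi$ by $\Phi_G$, losing a factor 2.

Next modify the configuration in two squares of side $Cr$ at the two ends. Join the clusters to the four endpoints in $\mathcal X$, and delete the other $\eta$- and $\zeta$-edges in the interior of these squares. By finite energy this costs $e^{-Cr^2}=e^{-o(N/L)}$.

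*Step 4: transfer to the layer.* By (A6), outside an event of $\mathbf P$-probability $n^Ce^{-2\nu N-c\sqrt\ell}$, the set $\partial D$ lies within $\sqrt\ell$ of the two clusters. This exception is negligible, since $N/L\ll\sqrt\ell$. Off it,
$$|\partial D|\le C\sqrt\ell\,N,\qquad\sum_xw(x)\le\int(U-U')+C\sqrt\ell\,N\le3M\ell N .$$
We have $h\sqrt\ell=o(1/L)$. So Lemma 2.1 and the lower bound in Proposition 3.2 give
$$e^{-\tau(h)N}\ge\phi_h^G(a\leftrightarrow b)\ge e^{-2\nu N-(\alpha+\varepsilon+o(1))N/L}.$$
Since $\varepsilon$ was arbitrary, the proposition follows. ∎

## 6. The critical layer at exponential precision

### 6.1 Good boxes

A *box* is a square $B=kz+[0,k]^2$ with $z\in\mathbb Z^2$. We write $rB$ for the concentric square of side $rk$. A path or cluster is *long* if its diameter is at least $k/2$. We call $B$ an *$\eta$-box* if $15B$ contains a long $\eta$-path, and define *$\zeta$-boxes* in the same way.

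Suppose that $9B$ contains no long $\eta$-path. Then the $\eta$-clusters meeting $7B$ are not long. The vertices of $\mathbb L\cap7B$ that they do not surround lie in a single *main* component of $\mathbb L\setminus\eta$. Every long path of $\mathbb L$ in $7B$ meets this component, because two adjacent vertices cannot be surrounded by two different outermost clusters.

Let $\sigma(B)$ be the spin of the main component. Adjacent boxes for which it is defined have the same value. Define $\sigma^*(B)$ from $\zeta$ in the same way.

Call $B$ **good** if the following three conditions hold.

- The square $11B$ lies in the rectangle of (A4).
- The square $9B$ contains no long $\eta$- or $\zeta$-path.
- For each choice of the two main signs, the rule (A1) produces in $5B$ no long $\omega$-path if the signs agree, and no long $\omega^*$-path if they disagree.

Goodness depends only on $\eta$, $\zeta$ and the labels in $9B$. Under $\Phi$, the main components exist and are the infinite ones with probability at least $1-Ce^{-ck}$. So (A2), (F1) and (A4) give, for $k$ large and every box satisfying the first condition,
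$$\mathbf P(B\text{ is not good}\mid\text{everything outside }11B)\le e^{-ck}.\tag{6.1}$$
Only $O(m/k)$ boxes meeting $G$ fail the first condition. Counting lattice animals gives
$$\mathbf P(\text{some connected set of }j\text{ boxes meeting }G\text{ contains no good box})\le m^2e^{-ckj}\qquad(j\ge Cm/k).\tag{6.2}$$
If $3B$ meets $\partial D$, then $B$ is not good. Indeed, $5B$ then contains long paths of both $\omega$ and $\omega^*$.

**Lemma 6.1.** There is an integer $C_1\ge c_0$ such that, for small $h\ge0$, large $n$ and $r\ge C_1N$,
$$\phi_h^{G_n}(a\leftrightarrow b,\ |\partial D|\ge r)\le e^{-(2\nu+1)N-cr}.$$

*Proof.* First let $h=0$, and fix a large $k$. Take $m=\lceil r/C'\rceil$, where $C'$ is a large constant. By (F1), $K$ leaves $G_{n,m}$ with probability at most $Ce^{-cm}$.

If it does not, pass to $\mathbf P$ using (F3) and Lemma 2.1. The set $\partial D$ meets a connected family of at least $cr/k^2$ boxes, none of which is good. By (6.2), the total probability is at most $e^{-cr}$ for $r\ge CN$.

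For $h>0$, Proposition 3.2 multiplies the weight of $D$ by at most $e^{Ch|\partial D|}$. Taking $C_1$ large finishes the proof. ∎

**Lemma 6.2.** Let $k$ be large, and let $B_1,\dots,B_r$ lie in distinct columns of boxes. Under any critical free measure, the probability that each $5B_i$ meets a long cluster is at most $e^{-c'kr}$, for a constant $c'>0$.

*Proof.* Use induction on $r$. Choose a vertex of $5B_1$ whose cluster has diameter $d\ge k/2$, and condition on that cluster. It meets at most $Cd/k$ of the squares $5B_i$, and the rest of the configuration again follows a free measure. So the probability is at most
$$Ck^2\sum_{d\ge k/2}e^{-cd}\,e^{-c'k(r-Cd/k)}.$$
This is at most $e^{-c'kr}$ if $c'$ is small and $k$ is large. ∎

### 6.2 The thickness is the gap between the crossings

From now on, take $G=G_{n,m}$ with $m=2(C_1+2)N$. Put $n'=n-\lceil\log^2n\rceil$ and
$$R=[-n',n']\times[-m/2,m/2].$$
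A *crossing* is a left–right crossing of $R$. By (A4), the measures $\Phi_G$ and $\Phi$ agree up to a factor 2 on $[-n',n']\times[-3m/4,3m/4]$.

**Proposition 6.3.** For every $\delta\in(0,1)$ there is $k$ such that, for large $n$, the following holds on $\mathcal X\cap\{|\partial D|\le C_1N\}$, outside an event of $\mathbf P$-probability at most $e^{-2\nu N-N/k}$.

For all crossings $\pi\subset\eta$ and $\pi'\subset\zeta$, all but $\delta N$ integers $x\in[-n,n]$ satisfy $|x|<n'$ and
$$|w(x)-(y-y')|+|\bar w(x)-(y-y')|\le Ck\qquad\text{whenever }(x,y)\in\pi,\ (x,y')\in\pi'.\tag{6.3}$$

*Proof.* Distances between boxes are counted in boxes. Call a box *examined* if it is within distance 1000 of a box meeting $\partial D\cup\pi\cup\pi'$. Keep only the columns of boxes contained in $\{|x|\le n'-20k\}$. Call such a column **regular** if its examined boxes satisfy the following.

- **(R1)** Any two $\eta$-boxes are within distance 100, and so are any two $\zeta$-boxes.
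- **(R2)** Every box that is neither an $\eta$-box nor a $\zeta$-box is good.
- **(R3)** No $5B$ meets a long $\omega$-cluster outside $D$, or a long $\omega^*$-cluster inside $D$.

*Step 1: most columns are regular.* No box meeting $\partial D\cup\pi\cup\pi'$ is good. By (6.2), outside probability $e^{-(2\nu+1)N}$ there are at most $CN/k$ examined boxes. They form at most three connected sets. So there are at most $n^Ce^{CN/k}$ ways to choose the examined set together with a subset of it.

Suppose that more than $\delta N/(2k)$ columns are irregular. Then at least $r=\lceil c\delta N/k\rceil$ columns, at mutual distance at least 20, fail the same condition in the same way. Fix these columns and the boxes witnessing the failures. We claim that the probability of this event is at most $e^{-2\nu N-c\delta N+o(N)}$. For $k$ large, the claim and a union bound complete Step 1.

For (R3), condition on $\mathcal X$ and $D$. Then apply Lemma 6.2 and (A6).

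For (R2), the two clusters realising $\mathcal X$ avoid $13B$ for each witness $B$. The event that $\mathcal X$ occurs in this way depends only on the complement of the squares $11B$. Apply (6.1) to each witness in turn, and then (A6).

For (R1), suppose that the witnesses are $\eta$-boxes; the other case is symmetric. Let $E$ be the event that $\eta$ has a crossing and that all $2r$ witnesses are $\eta$-boxes. It is increasing in $\eta$. By (A3)–(A5),
$$\Phi_G(E,\ \zeta\text{ has a crossing})\le\Phi_G(E)\,\Phi_G(\zeta\text{ has a crossing})\le\Phi(E)\,e^{-\nu N+o(N)}.$$
Fix the endpoints of the $\eta$-crossing, and apply (A5) to its cluster. Widen each of the $r$ columns by a factor 17. Outside mass $e^{-\nu N-c\delta N+o(N)}$, at least $r/2$ widened columns meet only middle pieces of length at most $k$.

In such a widened column the cluster has height at most $19k$. Hence one of the two witnesses $B$ has $17B$ away from the cluster. Given the cluster, (A4) bounds by $e^{-ckr}$ the probability that all these boxes are $\eta$-boxes. Thus $\Phi(E)\le e^{-\nu N-c\delta N+o(N)}$, which proves the claim.

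*Step 2: the signs in a regular column.* Remove from the plane the set $D$ and the two horizontal half-lines leaving $a$ and $b$. What remains is an upper region and a lower region.

Let $B$ be a good box of a regular column, within distance 1000 of a box of that column that meets $\partial D$. We claim that
$$(\sigma^*(B),\sigma(B))=\begin{cases}(+,+)&\text{if }B\text{ is in the upper region},\\(+,-)&\text{if }B\subset D,\\(-,-)&\text{if }B\text{ is in the lower region}.\end{cases}\tag{6.4}$$

Suppose that $B$ is in the upper region. If the signs disagreed, $5B$ would contain no long $\omega^*$-path. By duality a long $\omega$-path would cross $B$, contradicting (R3). So the signs agree, and a long $\omega^*$-path crosses $B$.

An $\omega$-circuit around this path would be long and disjoint from $D$. It would also meet the examined boxes between $B$ and $\partial D$, which (R3) excludes. The path therefore belongs to the upper boundary cluster, and $\sigma^*(B)=+$. The lower region is treated in the same way.

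Inside $D$, exchange the roles of $\omega$ and $\omega^*$. The signs disagree, and a long path of $K$ crosses $B$. Hence $\sigma(B)=-$. This proves (6.4).

*Step 3: regular columns satisfy (6.3).* Let $\Sigma_\eta$ and $\Sigma_\zeta$ be the smallest vertical stacks containing the examined $\eta$-boxes and $\zeta$-boxes of the column. Each has at most 101 boxes. Within the column, $\pi$ lies in $\Sigma_\eta$ and $\pi'$ lies in $\Sigma_\zeta$. By (R2), all other examined boxes are good. In particular, $\partial D$ lies in $\Sigma_\eta\cup\Sigma_\zeta$.

Let $B_+$ and $B_-$ be the highest and lowest boxes meeting $\partial D$. There is a good box $A_+$ at most 203 boxes above $B_+$, and a good box $A_-$ at most 203 boxes below $B_-$.

By (6.4), $\sigma(A_+)=+$. On the other hand, $3B_+$ contains a long path of $K$, on which $\sigma=-$. So some box from $B_+$ to $A_+$ is an $\eta$-box.

Suppose first that $B_+$ and $B_-$ are within distance 900. Since $\sigma^*(A_+)\ne\sigma^*(A_-)$, there is an examined $\zeta$-box between $A_-$ and $A_+$. Then $w(x)$, $\bar w(x)$ and $y-y'$ are all $O(k)$, and (6.3) holds.

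Otherwise $B_+\in\Sigma_\eta$ and $B_-\in\Sigma_\zeta$. Let $B$ be the box just below $\Sigma_\eta$, and $B'$ the box just above $\Sigma_\zeta$. Both are good. The boxes from $B'$ to $B$ avoid $\partial D$, so they all lie in the same one of the three regions.

There is no $\zeta$-box from $B$ to $A_+$, so $\sigma^*(B)=+$. There is no $\eta$-box from $B_-$ to $B'$, so $\sigma(B')=-$. By (6.4), the common region must be $D$. This proves (6.3). ∎

The $\eta$-path in $\mathcal X$ could run along the boundary of $G$ instead of crossing $R$. The next lemma deals with this.

On $\mathcal X\cap\{|\partial D|\le C_1N\}$, the domain wall of $\sigma^*$ contains a $\zeta$-path from $a'$ to $b'$ that runs inside $K$. So we may define $\Gamma$ to be the lowest $\zeta$-path from $a'$ to $b'$ in $\{|y|\le m/2\}$.

**Lemma 6.4.** Let $n$ be large and $|\partial D|\le C_1N$. Given $\mathcal X$ and $D$, with probability at least $\frac12$ the set $\eta$ has a crossing above $\Gamma$.

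*Proof.* Let $R'=[-n',n']\times[(C_1+1)N,(C_1+2)N]$. Couple $\omega$ outside $D$ with $\phi_0$ as in (F1). With probability $1-o(1)$, no cluster touching $D$ or the boundary of $G$ meets or surrounds a point of $R'$. Using the same coins, the spins in $R'$ then agree with those of (A2) with signs $(+,+)$.

In (A2), the infinite component of $\mathbb L\setminus\eta$ crosses $R'$ horizontally with probability $1-o(1)$. So with probability $1-o(1)$ there is a crossing of $R'$ on which $\sigma=+$.

Since $\sigma=-$ on $K$, the lower boundary of the $+$ cluster of this crossing in $R$ contains a crossing made of domain walls of $\sigma$. That crossing belongs to $\eta$ and lies above $K$. Hence it lies above $\Gamma$. ∎

## 7. Proof of Theorems 1 and 2

Subtract a constant from $f$ so that $\mathbb Ef(\xi_{t_1},\dots,\xi_{t_d})=0$. Fix $\varepsilon>0$, and take $\kappa$, $M$ and $F$ from Lemma 4.1. In this section, constants may depend on $f$ and $\varepsilon$. For $g:\mathbb Z\to\mathbb R$, put
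$$\mathcal F(g)=\frac1L\sum_{x=-n}^nF\big(g(x+\lfloor t_1L\rfloor)/\ell,\dots,g(x+\lfloor t_dL\rfloor)/\ell\big).$$
Note that $|\mathcal F|\le CN/L$.

**Proposition 7.1.** For small $h>0$ and then large $n$,
$$\phi_0^{G_n}\big[e^{\mathcal F(w)};\ a\leftrightarrow b,\ |\partial D|\le C_1N\big]\le e^{-2\nu N-(\alpha-2\varepsilon\kappa)N/L}.$$

*Proof.* Fix a small $\delta>0$, and take $k$ from Proposition 6.3. By (F3) and Lemma 2.1, we may pass to $\mathbf P$. By Lemma 6.4, we may require that $\eta$ has a crossing above $\Gamma$. These steps cost a constant factor.

For crossings $\pi,\pi'$ and $|x|<n'$, let $g_{\pi,\pi'}(x)$ be the difference of their maximal heights at $x$. Set $g_{\pi,\pi'}=0$ elsewhere. Proposition 6.3 gives
$$\mathcal F(w)\le\mathcal F(g_{\pi,\pi'})+C(\delta+k/\ell)N/L .$$
Its exceptional event contributes at most $e^{-2\nu N-N/k+CN/L}$, which is negligible for small $h$.

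For a path $\gamma$, let $H_\gamma(\eta)$ be the maximum of $e^{\mathcal F(g_{\pi,\pi'})}$ over crossings $\pi\subset\eta$ above $\gamma$ and crossings $\pi'\subset\gamma$ below $\pi$. The maximum of the empty set is $0$. Taking a maximum makes $H_\gamma$ increasing in $\eta$, even though $\mathcal F$ is not monotone.

We condition on the lowest path, as in [IOVW, II]. By (A3) and (A4),
$$\Phi_G[H_\Gamma(\eta)]\le\sum_\gamma\Phi_G(\Gamma=\gamma)\,\Phi_G[H_\gamma]\le4\,(\Phi\otimes\Phi)\Big[\max_{\pi\text{ above }\pi'}e^{\mathcal F(g_{\pi,\pi'})}\Big].$$
On the right, $\pi\subset\eta$ and $\pi'\subset\zeta$ are crossings in independent samples.

Sum over the $n^C$ choices of the four endpoints, and apply (A5) to both clusters. Outside mass $e^{-2\nu N-c\delta N+o(N)}$, all but $C\delta N$ abscissae are covered in both clusters by middle pieces of length at most $k$. At these abscissae, $g_{\pi,\pi'}=U-U'+O(k)$.

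Each crossing passes through every junction of its cluster. Since $\pi$ is above $\pi'$, we get $U-U'\ge-1$ at all common renewals, after shifting $\mathbb L$ onto $\mathbb Z^2$. Apply Lemma 4.1 on $[-n+C\delta N,\,n-C\delta N]$. Altogether, the left side of the proposition is at most
$$\exp\Big(-2\nu N-\big(\alpha-\varepsilon\kappa-C\delta-Ck/\ell\big)\frac NL+o(N)\Big).$$
Choose $\delta$ small, and then $h$ small. ∎

Let
$$V=\sum_x\Big(w(x)\wedge\frac{c_1}h-M\ell\Big)^+.$$
For small $h$ we have $\sum_x(w(x)\wedge\frac{c_1}h)=\sum_x(w(x)\wedge M\ell)+V$. Combine Proposition 7.1 with the upper bound in Proposition 3.2, using $2\Delta h\ell=1/L$ and $h=o(1/L)$. For small $h$ and then large $n$,
$$\phi_h^{G_n}\Big[\exp\Big(\frac\kappa L\sum_xf_x+\Delta hV\Big);\ a\leftrightarrow b,\ |\partial D|\le C_1N\Big]\le e^{-2\nu N-(\alpha-3\varepsilon\kappa)N/L}.\tag{7.1}$$

*Proof of Theorem 1.* Take $f=0$ in (7.1), and use Lemma 6.1 for the layers with $|\partial D|>C_1N$. This gives $\tau(h)\ge2\nu+(\alpha-3\varepsilon)/L$ for small $h$. Proposition 5.1 gives the matching upper bound and the identity $\tau(0)=2\nu$. ∎

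*Proof of Theorem 2.* Divide (7.1) by $\phi_h^{G_n}(a\leftrightarrow b)$, and use Theorem 1. For small $h$ and then large $n$,
$$\mathbb E_{n,h}\Big[\exp\Big(\frac\kappa L\sum_xf_x+\Delta hV\Big);\ |\partial D|\le C_1N\Big]\le e^{4\varepsilon\kappa N/L}.\tag{7.2}$$
By Markov's inequality and Lemma 6.1, the probability that $\sum_xf_x>5\varepsilon N$ is exponentially small in $N$. The same argument applies to $-f$. ∎

## 8. Proof of Theorem 3

The area law gives no information on thicknesses much larger than $1/h$. We control these separately.

**Proposition 8.1.** There is a constant $C_2$ such that
$$\lim_{h\downarrow0}\ \limsup_{n\to\infty}\ \frac1N\,\mathbb E_{n,h}\sum_xw(x)\,\mathbf 1\{w(x)>C_2/h\}=0 .$$

*Proof.* Call a column $x$ *thick* if $\bar w(x)>5\ell$.

*Step 1: long thick stretches are costly.* For $n$ larger than a constant and $h$ small,
$$\phi_h^{G_n}(a\leftrightarrow b,\ \text{every column }x\ne0\text{ is thick})\le Ce^{-2\nu N-4N/L}.\tag{8.1}$$
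Indeed, by Lemma 6.1 we may assume $|\partial D|\le C_1N$. Use (F3), Lemma 2.1, Lemma 6.4 and Proposition 6.3 with $\delta=\frac1{10}$. Outside $\phi_0^{G_n}$-mass $Ce^{-2\nu N-N/k}$, at least $\frac9{10}N-1$ columns have $w(x)\ge5\ell-Ck$. Proposition 3.2 now gives (8.1).

Consider a free vertical strip of width $d$, with one point fixed on each side. Let $p$ be the probability that the two points lie in one cluster whose $d$ columns are all thick. This event is increasing. Join the strip to its mirror image by one open edge, and use FKG and (8.1). Since $\alpha<3$, Theorem 1 gives, for $d$ larger than a constant,
$$p\le Ce^{-\tau(h)d-d/L}.\tag{8.2}$$

*Step 2: cutting.* Suppose that $r$ given columns are not thick. Delete the edges of $K$ crossing them. On both sides of each cut, open a vertical segment spanning the section of $D$. Each segment has length at most $5\ell$, and we mark its lowest point.

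This turns $K$ into $r+1$ connected pieces, one in each of the resulting strips. Given the marks, the map is at most $e^{C\ell r}$-to-one. It changes $O(\ell r)$ edges and vertices. By finite energy and (F3),
$$\phi_h^{G_n}(K)\le e^{C\ell r}\prod_i\phi_h^{\text{strip }i}(\text{piece }i\text{ is a cluster}).\tag{8.3}$$

*Step 3: counting bubbles.* A *bubble* is a maximal interval of thick columns. Its *size* is the sup-norm diameter of the part of $K$ in the corresponding strip. Let $N_s$ be the number of bubbles of size $s$, and suppose $s\ge C_2/h$.

On $\{N_s\ge j\}$, select $j$ such bubbles and cut at the columns adjacent to them. We sum (8.3) over all possibilities, in three parts.

- There are at most $(eN/j)^j$ choices of left endpoints. For each bubble, there are at most $Cs^2$ choices of its width $d\le s$ and of the vertical displacement between its marks.
- Each bubble contributes at most $e^{-\tau(h)d-cs/L}$. This follows from (F1) when $d\le c's$, for a small constant $c'$, and from (8.2) otherwise.
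- Each of the at most $j+1$ other strips, of width $d$, contributes at most $C(d+1)e^{-\tau(h)d}$ after summing over its vertical displacement. This follows from (F1) and (F2). The product of the prefactors is at most $(CN/j)^{j+1}$.

We have $s/L\ge2\Delta C_2\ell$. So for $C_2$ large, the factors $e^{C\ell}s^2$ are absorbed by $e^{-cs/L}$. Dividing by the lower bound in (F2) gives
$$\mathbb P_{n,h}(N_s\ge j)\le C_hN^2\big((CN/j)^2e^{-cs/L}\big)^j .$$
Summing over $j$, or using $j=1$ and $N_s\le N$, we obtain
$$\mathbb E_{n,h}N_s\le CNe^{-cs/(2L)}+C_h\log N,\qquad\mathbb E_{n,h}N_s\le C_hN^5e^{-cs/L}.$$

A column with $w(x)>C_2/h$ lies in a bubble of size greater than $C_2/h$. A bubble of size $s$ contains area at most $s^2$. Use the first bound for $s\le\log^2N$ and the second for larger $s$. The limsup in the proposition is then at most
$$C\sum_{s\ge C_2/h}s^2e^{-cs/(2L)},$$
which tends to $0$ with $h$. ∎

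*The mean thickness.* Theorem 2 gives, for every $M$,
$$\frac1{N\ell}\,\mathbb E_{n,h}\sum_x\big(w(x)\wedge M\ell\big)\longrightarrow\mathbb E[\xi_0\wedge M]$$
as $n\to\infty$ and then $h\downarrow0$. Letting $M\to\infty$ gives the lower bound $2\alpha/3$.

For the upper bound, fix $\varepsilon>0$ and take $M$ as in Section 7 with $f=0$. For small $h$,
$$\sum_xw(x)\le\sum_x\big(w(x)\wedge M\ell\big)+\frac{2C_2}{c_1}\,V+\sum_xw(x)\,\mathbf 1\{w(x)>C_2/h\}.$$
By (7.2) and Lemma 6.1, we have $V\le10\varepsilon\ell N$ outside an event of exponentially small probability. We always have $V\le c_1N/h$. The last sum is handled by Proposition 8.1. Since $C_2$ and $c_1$ do not depend on $\varepsilon$, the first claim of Theorem 3 follows.

*The adsorption.* By the Edwards–Sokal coupling, the probability that $s_z\notin\{1,2\}$ equals $\frac{q-2}q$ times the probability that an $\omega$-circuit surrounds $z$. Let $\theta(h)$ be the $\phi_h$-probability that no circuit surrounds $z$. This is the wired percolation probability, which is right-continuous. Hence $\theta(h)\to\theta_c$ as $h\downarrow0$.

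Condition on $D$, and compare with the unconditioned measure $\phi_h^{G_n}$ using (F1).

- For $z\in D$, the probability of being surrounded increases by $\theta(h)+O(e^{-c\,d(z,\partial D)})$.
- For $z\notin D$, it changes by $O(e^{-c\,d(z,\partial D)})$.

Therefore
$$W_n(h)=\frac{q-2}q\,\theta(h)\,\frac1N\,\mathbb E_{n,h}\sum_xw(x)+O\Big(\frac1N\,\mathbb E_{n,h}|\partial D|\Big).$$
By Lemma 6.1, the error term is bounded uniformly in small $h$ as $n\to\infty$. This completes the proof of Theorem 3. ∎
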